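\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem \ref{thm:A}}
\newtheorem*{thmB}{Theorem \ref{thm:B}}
\newtheorem*{thmC}{Theorem \ref{thm:C}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\X{\mathcal{X}}
\def\E{\mathcal{E}}
\def\M{\mathcal{M}}
\def\eps{\varepsilon}
\newcommand{\Out}[1]{\mathrm{Out}(F_{#1})}
\newcommand{\Aut}[1]{\mathrm{Aut}(F_{#1})}
\newcommand{\SAut}[1]{\mathrm{SAut}(F_{#1})}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
{\LARGE\scshape Automorphism groups of free groups: unbounded representations of finite index subgroups\par}
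\bigskip

\begin{minipage}{0.8\textwidth}
\textsc{Abstract.} Let $\Gamma$ be any subgroup of finite index in $\Aut n$ or $\Out n$, with $n$ large. We prove that a homomorphism from $\Gamma$ to a real algebraic group of real rank at most $2^{n-C\sqrt n}$ either has bounded image or sends some transvection to a non-trivial unipotent element. Consequently, in this range of ranks, every homomorphism from $\Gamma$ to a cocompact lattice has finite image. Every homomorphism from $\Gamma$ to the fundamental group of a closed negatively curved manifold, of any dimension, is trivial. The main tool is a fixed point theorem for Hadamard manifolds in which only most conjugates of a subgroup $\Aut k$ of bounded rank are assumed to have fixed points.
\end{minipage}
\end{center}

\section{Introduction}

Let $n\geqslant 3$. By Margulis's superrigidity theorem, an unbounded real representation of a finite index subgroup of $\GL_n(\Z)$ sends some elementary matrix to a non-trivial unipotent. In particular, such a subgroup has only finite images in cocompact lattices of semisimple Lie groups. Our subject is the corresponding statement for $\Aut n$ and $\Out n$.

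The role of elementary matrices is played by \emph{transvections}. These are the automorphisms which, for some splitting $F_n=A*\langle x\rangle$ and some $w\in A$, fix $A$ pointwise and send $x$ to $xw$. We use the same name for their images in $\Out n$.

The earlier results closest to ours are the following.
\begin{enumerate}
\item Kielak~\cite{Ki}, extending work of Potapchik and Rapinchuk~\cite{PR}, showed that for $n\geqslant6$ the complex representations of $\Out n$ of dimension less than $\binom{n+1}2$ factor through $\GL_n(\Z)$. His argument depends on finite subgroups, and so does not apply to general subgroups of finite index.
\item Grunewald and Lubotzky~\cite{GL} obtained many arithmetic quotients of finite index subgroups of $\Aut n$ from the action on the homology of finite index subgroups of $F_n$. They also showed that $\Out 3$ virtually maps onto $F_2$, so that nothing like superrigidity holds for $n=3$.
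\item Formanek and Procesi~\cite{FP} proved that $\Aut n$ is not linear for $n\geqslant3$. Hanany~\cite{Ha} has recently shown that the inner automorphisms have virtually unipotent image in every complex representation of this group. This does not say which unbounded images can occur.
\item Kaluba, Kielak and Nowak~\cite{KKN} established property (T) for $\Aut n$, $n\geqslant6$. This forces images in $\mathrm{SO}(d,1)$ and $\mathrm{SU}(d,1)$ to be bounded, but does not by itself do so for $\mathrm{Sp}(d,1)$ or for groups of higher rank.
\end{enumerate}

In the statements below, $k$ and $C$ are absolute constants. In particular they do not depend on the index of $\Gamma$. We prove

\begin{thmA}
Let $n\geqslant 2k$, and let $\Gamma$ have finite index in $\Aut n$ or $\Out n$. Let $L\leqslant\GL_d(\R)$ be a real algebraic group of real rank at most $2^{n-C\sqrt n}$, and let $\rho\colon\Gamma\to L$ be a homomorphism. Then either $\rho(\Gamma)$ is relatively compact, or some transvection in $\Gamma$ is sent to a non-trivial unipotent element.
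\end{thmA}

This covers all complex representations of dimension at most $2^{n-C\sqrt n}$. In the second alternative the homology of a finite cover is visible in the Lie algebra of $L$; see Corollary~\ref{cor:homology}. When the target has no unipotent elements, the answer is complete.

\begin{thmB}
Let $n\geqslant2k$, let $\Gamma$ have finite index in $\Aut n$ or $\Out n$, and let $r\leqslant2^{n-C\sqrt n}$ be a positive integer.
\begin{enumerate}
\item[(i)] Let $\Lambda$ be a cocompact lattice in a connected semisimple Lie group with finite centre whose simple factors have real rank at most $r$. Then every homomorphism $\Gamma\to\Lambda$ has finite image.
\item[(ii)] Let $M$ be a closed Riemannian manifold of non-positive curvature such that $\pi_1(M)$ does not contain $\Z^{r+1}$. Then every homomorphism $\Gamma\to\pi_1(M)$ is trivial.
\end{enumerate}
\end{thmB}

Part (ii) applies whenever $\dim M\leqslant r$, and to negatively curved $M$ of every dimension.

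The argument has a geometric half and an algebraic half. The geometric half is the following local-to-global principle, which involves no bound on rank or dimension.

\begin{thmC}
There are absolute constants $k$ and $C_1$ with the following property. Let $n\geqslant k$, and let a finite index subgroup $\Gamma\leqslant\Aut n$ act by isometries on a Hadamard manifold without a global fixed point. Then the group $\Gamma\cap g^{-1}\Aut k\,g$ has no fixed point for a proportion at least $2^{-C_1\sqrt n}$ of the cosets $g\Gamma$.
\end{thmC}

For the algebraic half, suppose that the transvections have finite order in the image. We show that a finite index subgroup of $\Aut k$ then acquires $2^{n-2k+1}$ pairwise commuting conjugates. In a group of real rank $r$, at most $r$ of them can be unbounded. Comparing the two proportions gives the results.

Several ideas are borrowed. Fixed point criteria in terms of angles between subgroups go back to Dymara--Januszkiewicz~\cite{DJ} and Ershov--Jaikin-Zapirain~\cite{EJ}, and energy arguments for maps from complexes to non-positively curved targets to Wang~\cite{Wa} and Izeki--Nayatani~\cite{IN}. Here we must allow some vertex stabilisers to have no fixed point. The way in which we discard these is close in spirit to the study of small sets of faces in high-dimensional expanders~\cite{KKL}. Lemma~\ref{lem:quadratic} is a form of an argument of Gersten~\cite{Ge} and Bridson~\cite{Br}. Section~\ref{sec:transvections} starts from the observation behind the centrality arguments of Bass--Milnor--Serre~\cite{BMS}.

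We do not prove full superrigidity. The bound on the rank remains, and the representations with unipotent transvections are not classified here.

\section{Notation and preliminaries}

Fix a basis $a_1,\dots,a_n$ of $F_n$. Automorphisms act on the left. We write $[m]=\{1,\dots,m\}$. For $I\subseteq[n]$, let $G_I\leqslant\Aut n$ consist of the automorphisms which preserve $\langle a_i\mid i\in I\rangle$ and fix the other basis elements. Put $G_m=G_{[m]}$; this is the standard copy of $\Aut m$. The \emph{Nielsen generators} $a_i\mapsto a_ia_j^{\pm1}$ and $a_i\mapsto a_j^{\pm1}a_i$, for distinct $i,j\in[m]$, generate its subgroup $\SAut m$ of index two.

We need the quantitative form of property (T).

\begin{thm}[Kaluba, Kielak, Nowak~\cite{KKN}]\label{thm:KKN}
There is $\kappa>0$ such that the following holds for all $m\geqslant9$. If $V$ is a unitary representation of $\SAut m$ without non-zero invariant vectors, then every $v\in V$ is moved by at least $\kappa\|v\|/\sqrt m$ by some Nielsen generator.
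\end{thm}

By complexification this also applies to orthogonal representations on real Hilbert spaces.

\begin{dfn}
Subgroups $A,B\leqslant H$ are \emph{$\lambda$-independent in $H$} if, in every orthogonal representation $V$ of $H$,
\[
|\langle u,v\rangle-\langle Pu,Pv\rangle|\leqslant\lambda\|u\|\|v\|\qquad\text{for all }u\in V^A,\ v\in V^B,
\]
where $P$ is the orthogonal projection onto $V^H$.
\end{dfn}

Suppose that this holds, and let $O$ be a finite transitive $H$-set. Let $S\subseteq O$ be $A$-invariant, and let $S'\subseteq O$ be $B$-invariant with $|S'|\leqslant\alpha|O|$. Applying the definition to the indicator functions gives
\begin{equation}\label{eq:mixing}
|S\cap S'|\leqslant\frac{|S||S'|}{|O|}+\lambda\sqrt{|S||S'|}\leqslant(\alpha+\lambda)\big(|S|+|S'|\big).
\end{equation}

\begin{lem}\label{lem:angles}
There is a constant $C_0\geqslant1$ with the following property. Let $m\geqslant9$ and $1\leqslant b\leqslant m/2$ be integers, and let $I,J\subseteq[m]$ be disjoint sets of size at most $b$. Then $G_{[m]\smallsetminus I}$ and $G_{[m]\smallsetminus J}$ are $(C_0b^2/m)$-independent in $G_m$.
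\end{lem}
\begin{proof}
Enlarging $I$ and $J$, we may assume that both have size $b$. Each of the two subgroups contains an element outside $\SAut m$. So, on the subspace of $\SAut m$-invariant vectors, their fixed vectors are exactly the $G_m$-invariant ones. It therefore suffices to consider a representation $V$ of $G_m$ with no non-zero $\SAut m$-invariant vector.

Put $s=\lfloor m/b\rfloor\geqslant2$, and choose disjoint sets $I_1=I,I_2=J,I_3,\dots,I_s\subseteq[m]$ of size $b$. Embed the symmetric group $S_s$ in $G_m$ by letting it permute these sets through order-preserving bijections. Let $V_j$ be the fixed space of $G_{[m]\smallsetminus I_j}$, let $P_1$ be the projection onto $V_1$, and let $\sigma=(1\,2)\in S_s$. The operator $D=P_1\sigma|_{V_1}$ is self-adjoint. Since $V_2=\sigma V_1$, it is enough to bound $\|D\|$.

Take a unit vector $y\in V_1$ and put $t=\langle Dy,y\rangle$. The stabiliser of $1$ in $S_s$ fixes $y$, so $y_{\pi(1)}=\pi y$ defines vectors $y_j\in V_j$. By double transitivity, $\langle y_i,y_j\rangle=t$ for $i\neq j$. A Nielsen generator fixes all but at most two of the $y_j$, and hence moves $\sum y_j$ by at most $4$. Theorem~\ref{thm:KKN} gives
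\[
0\leqslant s+s(s-1)t=\Big\|\sum y_j\Big\|^2\leqslant16m/\kappa^2 .
\]
As $s\geqslant m/2b$ and $s-1\geqslant m/4b$, we get $|t|\leqslant\max\{4b/m,\,128b^2/\kappa^2m\}$. Finally, $\|D\|$ is the supremum of $|t|$ over all $y$.
\end{proof}

A \emph{Hadamard manifold} is a complete, simply connected, finite-dimensional Riemannian manifold of non-positive sectional curvature. We write $\log_x$ for the inverse of its exponential map at $x$, and use the following standard facts.
\begin{itemize}
\item A group of isometries with a finite orbit has a fixed point.
\item A non-empty fixed point set is a complete connected totally geodesic submanifold, whose tangent vectors are the invariant ones.
\item The function $d^2$ is smooth, and the gradient of $d(\cdot,y)^2$ at $x$ is $-2\log_xy$.
\item For all points $x,y,z$ we have
\begin{equation}\label{eq:cosine}
2\langle\log_xy,\log_xz\rangle\geqslant d(x,y)^2+d(x,z)^2-d(y,z)^2 .
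\end{equation}
\end{itemize}

\begin{dfn}
Let $G$ be a group. A \emph{$G$-bundle} consists of a finite non-empty $G$-set $\Omega$, Hadamard manifolds $X_\omega$ for $\omega\in\Omega$, and an action of $G$ on $\X=\bigsqcup X_\omega$ in which $g$ maps $X_\omega$ isometrically onto $X_{g\omega}$.

For $H\leqslant G$, we call $\omega$ \emph{$H$-elliptic} if the stabiliser of $\omega$ in $H$ fixes a point of $X_\omega$. We denote by $\eps(H)$ the proportion of points of $\Omega$ which are not $H$-elliptic.
\end{dfn}

The set of $H$-elliptic points is $H$-invariant. The number $\eps(H)$ is monotone in $H$, and is unchanged when $H$ is replaced by a conjugate or by a subgroup of finite index.

If $\Gamma\leqslant G$ has finite index and acts on a Hadamard manifold $X$, we have the \emph{induced bundle} $\X=G\times_\Gamma X$ over $\Omega=G/\Gamma$. In it, the stabiliser of $g\Gamma$ in $H$ acts on its fibre in the way that $\Gamma\cap g^{-1}Hg$ acts on $X$.

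\section{Triangles of groups with few bad vertices}

Throughout this section we put
\[
\eta=10^{-2},\qquad\theta=10^{-4},\qquad\lambda=10^{-8}.
\]

\begin{dfn}
An \emph{independent triangle} in a group $G$ consists of subgroups $H_1,H_2,H_3$ and $E_{ij}=E_{ji}\leqslant H_i\cap H_j$ such that, whenever $\{i,j,l\}=\{1,2,3\}$,
\begin{enumerate}
\item[(a)] $E_{ij}$ and $E_{il}$ are $\lambda$-independent in $H_i$;
\item[(b)] $H_i$ and $E_{jl}$ are $\lambda$-independent in $G$.
\end{enumerate}
Given a $G$-set, we call its $H_i$-orbits \emph{vertices of type $i$} and its $E_{ij}$-orbits \emph{edges of type $ij$}.
\end{dfn}

By (b), the groups $H_i$ and $H_j$ are also $\lambda$-independent in $G$. An edge of type $ij$ is contained in one vertex of type $i$ and in one of type $j$.

The first step is to enlarge a small exceptional set so that every surviving edge is almost intact.

\begin{lem}[Pruning Lemma]\label{lem:pruning}
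Let $G$ contain an independent triangle, and let $\Omega$ be a finite transitive $G$-set. Every $Z_0\subseteq\Omega$ with $|Z_0|\leqslant\lambda^2|\Omega|$ lies in a set $Z$ with $|Z|\leqslant\lambda|\Omega|$ such that each edge $e$ satisfies $e\subseteq Z$ or $|e\cap Z|\leqslant\eta|e|$.
\end{lem}
\begin{proof}
We start with $Z=Z_0$ and enlarge it step by step. Call a vertex $O\not\subseteq Z$ \emph{crowded} if $|O\cap Z|>\theta|O|$, and an edge $e\not\subseteq Z$ crowded if $|e\cap Z|>\eta|e|$. If there is a crowded vertex, add one to $Z$. Otherwise add a crowded edge, and if there is none, stop. The process terminates. We show by induction that $|Z|\leqslant\lambda|\Omega|$ throughout.

Consider the process up to some step, and assume that the bound held before that step. Put $z=|Z_0|$. Let $s$ and $t$ be the sums of the sizes of the edges, respectively vertices, added so far. Every added edge or vertex was crowded because of $Z_0$ and of the edges and vertices added earlier. Those of its own type are disjoint from it. We estimate the other contributions.

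\smallskip\noindent\textbf{Vertices of type $i$.} In total, $Z_0$ contributes at most $z$, and the earlier edges at most $s$. For $j\neq i$, the union of the vertices of type $j$ added before the last step has size at most $\lambda|\Omega|$. By \eqref{eq:mixing} it contributes at most $2\lambda t$. Summing over $i$ gives $\theta t\leqslant3z+3s+12\lambda t$, and so
\begin{equation}\label{eq:t}
t\leqslant6(z+s)/\theta .
\end{equation}

\smallskip\noindent\textbf{Edges of type $ij$.} Again $Z_0$ contributes at most $z$. Earlier vertices of type $i$ or $j$ contribute nothing, since an edge meeting one of them is already contained in $Z$. By (b) and \eqref{eq:mixing}, the earlier vertices of the third type $l$ contribute at most $2\lambda(s+t)$.

Next consider the earlier edges of type $il$. Let $O$ be a vertex of type $i$ containing an added edge of type $ij$. Let $S$ be the union of these edges, and let $e$ be the last of them to be added. Let $S'\subseteq O$ be the union of the edges of type $il$ in $O$ added before $e$. Just before $e$ was added, $O$ was neither contained in $Z$ nor crowded. Hence $|S'|\leqslant\theta|O|$. By (a) and \eqref{eq:mixing},
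\[
|S\cap S'|\leqslant(\theta+\lambda)(|S|+|S'|).
\]
Summing over $O$, we see that the edges of type $il$ contribute at most $(\theta+\lambda)s$. The same holds for type $jl$. Summing over the three types of edges and using \eqref{eq:t}, we obtain
\[
\eta s\leqslant3z+6\lambda(s+t)+6(\theta+\lambda)s\leqslant4z+\tfrac12\eta s .
\]

Thus $s\leqslant800z$, and \eqref{eq:t} gives $|Z|\leqslant z+s+t\leqslant5\cdot10^7z\leqslant\lambda|\Omega|$.
\end{proof}

\begin{prop}\label{prop:triangle}
Let $G$ contain an independent triangle, and consider a $G$-bundle over a transitive $G$-set $\Omega$. Suppose that all but at most $\lambda^2|\Omega|$ points of $\Omega$ are $H_i$-elliptic for every $i\in\{1,2,3\}$. Then every point of $\Omega$ is $G$-elliptic.
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:pruning} to the set $Z_0$ of exceptional points. Put $\Omega'=\Omega\smallsetminus Z$ and $\Omega_i=H_i\Omega'$. All points of $\Omega_i$ are $H_i$-elliptic.

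\smallskip\noindent\textbf{Step 1: the energy.} Let $\M_i$ be the set of $H_i$-equivariant sections of $\X$ over $\Omega_i$. It is non-empty, and it is the fixed point set of $H_i$ in the Hadamard manifold $\prod_{\omega\in\Omega_i}X_\omega$. On $\M=\M_1\times\M_2\times\M_3$ consider the smooth function
\[
\E(f_1,f_2,f_3)=\sum_{\omega\in\Omega'}\ \sum_{i<j}d\big(f_i(\omega),f_j(\omega)\big)^2 .
\]
We claim that $\|\nabla\E\|^2\geqslant4\E$ everywhere.

Fix $(f_1,f_2,f_3)\in\M$. The group $H_i$ acts orthogonally on
\[
V_i=\bigoplus_{\omega\in\Omega_i}T_{f_i(\omega)}X_\omega .
\]
Let $P_i$ be the projection onto the invariant vectors, which form the tangent space of $\M_i$. Define $u_{ij}\in V_i$ by $u_{ij}(\omega)=\log_{f_i(\omega)}f_j(\omega)$ for $\omega\in E_{ij}\Omega'$, and by zero elsewhere. This vector is $E_{ij}$-invariant. Let $u'_{ij}$ agree with $u_{ij}$ on $\Omega'$ and vanish elsewhere. Then
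\[
\sum_{i\neq j}\|u'_{ij}\|^2=2\E,\qquad\|\nabla\E\|^2=4\sum_i\|P_i(u'_{ij}+u'_{il})\|^2,
\]
where $\{i,j,l\}=\{1,2,3\}$ in the second sum.

The length of $u_{ij}(\omega)$ is constant on each edge of type $ij$. An edge which meets $\Omega'$ has a proportion at most $\eta$ of its points in $Z$. Therefore
\[
\|u_{ij}-u'_{ij}\|^2\leqslant\eta\|u_{ij}\|^2,\qquad(1-\eta)\|u_{ij}\|^2\leqslant\|u'_{ij}\|^2 .
\]
Together with (a), these inequalities give
\[
\big\langle(1-P_i)u'_{ij},(1-P_i)u'_{il}\big\rangle\leqslant(\lambda+2\sqrt\eta)\|u_{ij}\|\|u_{il}\|\leqslant\tfrac18\big(\|u'_{ij}\|^2+\|u'_{il}\|^2\big).
\]
We also have $\langle P_iu'_{ij},P_iu'_{il}\rangle\leqslant\frac14\|P_i(u'_{ij}+u'_{il})\|^2$. Summing over $i$, and using \eqref{eq:cosine} for the lower bound, we find
\[
\tfrac12\E\leqslant\sum_i\langle u'_{ij},u'_{il}\rangle\leqslant\tfrac1{16}\|\nabla\E\|^2+\tfrac14\E .
\]
This proves the claim.

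\smallskip\noindent\textbf{Step 2: a zero of the energy.} Pick $p\in\M$. The function $\sqrt\E+\frac12d(p,\cdot)$ is continuous and proper, so it attains a minimum. If $\E$ were positive there, the gradient of $\sqrt\E$ would have length at most $\frac12$. By Step 1 its length is at least $1$. Hence $\E$ vanishes at the minimum, which gives sections $f_i\in\M_i$ that agree on $\Omega'$.

\smallskip\noindent\textbf{Step 3: a finite orbit.} Regard $\X$ as a discrete $G$-set, and let $\xi_i\in\ell^2(\X)$ be the indicator function of $f_i(\Omega_i)$. It is $H_i$-invariant, and $\|\xi_i\|^2\leqslant|\Omega|$. Moreover
\[
\langle\xi_1,\xi_2\rangle\geqslant|\Omega'|\geqslant(1-\lambda)|\Omega|>\lambda\|\xi_1\|\|\xi_2\| .
\]
Since $H_1$ and $H_2$ are $\lambda$-independent in $G$, the space $\ell^2(\X)$ contains a non-zero $G$-invariant vector. So $G$ has a finite orbit in $\X$. This orbit meets every fibre. The stabiliser of each $\omega$ therefore has a finite orbit in $X_\omega$, and hence a fixed point.
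\end{proof}

\begin{thm}\label{thm:C}
There are absolute constants $k$ and $C_1$ with the following property. Let $n\geqslant k$, and let a finite index subgroup $\Gamma\leqslant\Aut n$ act by isometries on a Hadamard manifold without a global fixed point. Then the group $\Gamma\cap g^{-1}G_kg$ has no fixed point for a proportion at least $2^{-C_1\sqrt n}$ of the cosets $g\Gamma$.
\end{thm}
\begin{proof}
We work in the induced bundle, where $\eps(G_n)=1$. We have to bound $\eps(G_k)$ from below. Put $c=\sqrt{\lambda/4C_0}$, and fix an integer $k\geqslant18$ with $c\sqrt k\geqslant2$.

Let $k<m\leqslant n$ and $b=\lfloor c\sqrt m\rfloor$. Then $c\sqrt m/2\leqslant b\leqslant m/4$. Choose disjoint sets $I_1,I_2,I_3\subseteq[m]$ of size $b$, and put
\[
H_i=G_{[m]\smallsetminus I_i},\qquad E_{ij}=G_{[m]\smallsetminus(I_i\cup I_j)} .
\]
This is an independent triangle in $G_m$, by Lemma~\ref{lem:angles}. Indeed, (a) holds because $H_i\cong\Aut{m-b}$ and $C_0b^2/(m-b)\leqslant\lambda$, and (b) holds because $C_0(2b)^2/m\leqslant\lambda$.

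Apply Proposition~\ref{prop:triangle} to each $G_m$-orbit in $\Omega$. In an orbit whose points are not $G_m$-elliptic, a proportion greater than $\lambda^2$ of the points fail to be $H_i$-elliptic for some $i$. Each $H_i$ is conjugate to $G_{m-b}$, so
\[
\lambda^2\eps(G_m)\leqslant3\eps(G_{m-b}).
\]
Now $\sqrt{m-b}\leqslant\sqrt m-c/4$. Starting from $m=n$, we therefore reach some $m'\leqslant k$ in at most $4\sqrt n/c$ steps. Hence
\[
\eps(G_k)\geqslant\eps(G_{m'})\geqslant(\lambda^2/3)^{4\sqrt n/c}.\qedhere
\]
\end{proof}

\section{Transvections and commuting conjugates}\label{sec:transvections}

From now on $k$ is the constant of Theorem~\ref{thm:C}, and $n\geqslant2k$. Put $A=\langle a_1,\dots,a_k\rangle$. For $w\in A$, let $\tau_w$ be the transvection which sends $a_n$ to $a_nw$ and fixes the other basis elements. Let
\[
T=\{\tau_w\mid w\in A\}\cong A .
\]
For $g\in G_k$ we have $g\tau_wg^{-1}=\tau_{g(w)}$.

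\begin{prop}\label{prop:commuting}
Let $N$ be a normal subgroup of $\Aut n$ such that $T\cap N$ has finite index in $T$. Then there are a finite index subgroup $\Theta\leqslant G_k$ and a family of $2^{n-2k+1}$ conjugates of $\Theta$ whose images in $\Aut n/N$ commute pairwise.
\end{prop}
\begin{proof}
The subgroup $K=\{w\in A\mid\tau_w\in N\}$ is characteristic and of finite index in $A$. Let $\Theta$ be the kernel of $G_k\to\mathrm{Aut}(A/K)$. Modulo $N$, the group $\Theta$ commutes with $T$, and hence with
\[
B=\langle T,\ G_{[n]\smallsetminus[k]}\rangle .
\]
Write $y_j=a_{k+j}$ and $Y=\langle y_1,\dots,y_{n-k}\rangle$. For $u=(u_1,\dots,u_k)\in Y^k$, let $\gamma_u$ fix $Y$ pointwise and send $a_i$ to $a_iu_i$ for $i\leqslant k$. The map $u\mapsto\gamma_u$ is a homomorphism.

\smallskip\noindent\textbf{Step 1.} We claim that if $u_1,\dots,u_k$ form part of a basis of $Y$, then $\Theta$ commutes with $\gamma_u\Theta\gamma_u^{-1}$ modulo $N$.

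The group $G_{[n]\smallsetminus[k]}$ centralises $\Theta$. Conjugating by one of its elements, we may assume that $u_i=y_i$. Define automorphisms by
\[
\sigma\colon a_i\leftrightarrow y_i,\qquad\beta\colon y_i\mapsto a_iy_i,\qquad\beta'\colon y_i\mapsto a_iy_i^{-1}\qquad(1\leqslant i\leqslant k),
\]
all other basis elements being fixed. Then $\beta,\beta'\in B$ and $\sigma\Theta\sigma^{-1}\leqslant B$. Both $\gamma_u\beta'$ and $\beta\sigma$ send $a_i$ to $a_iy_i$ and $y_i$ to $a_i$, so they are equal. Since $\beta'$ centralises $\Theta$ modulo $N$, the group $\gamma_u\Theta\gamma_u^{-1}$ has the same image in $\Aut n/N$ as
\[
(\gamma_u\beta')\Theta(\gamma_u\beta')^{-1}=\beta(\sigma\Theta\sigma^{-1})\beta^{-1}\leqslant B .
\]
The claim follows.

\smallskip\noindent\textbf{Step 2.} For $S\subseteq[n-2k+1]$ define $w^S\in Y^k$ by
\[
w^S_i=\prod_{j\in S}y_{j+i-1},
\]
the product being taken in increasing order of $j$. Put $\Theta_S=\gamma_{w^S}\Theta\gamma_{w^S}^{-1}$.

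Let $S\neq S'$, and let $j$ be the least element of their symmetric difference. After cancelling the common initial segments, the word $u_i=(w_i^S)^{-1}w_i^{S'}$ contains exactly one occurrence of $y_{j+i-1}^{\pm1}$, and all its other letters have larger index. Replacing $y_{j+i-1}$ by $u_i$ successively for $i=1,\dots,k$ therefore turns the basis of $Y$ into another basis. By Step 1, $\Theta$ commutes with $\gamma_u\Theta\gamma_u^{-1}$ modulo $N$. Conjugating by $\gamma_{w^S}$ shows that $\Theta_S$ commutes with $\Theta_{S'}$ modulo $N$.
\end{proof}

The next two lemmata restrict the possible images of $T$.

\begin{lem}\label{lem:quadratic}
Let $q\colon\Aut n\to\R$ be invariant under conjugation, and suppose that its restriction to each finitely generated abelian subgroup is a quadratic form. Then $q$ vanishes on $T$.
\end{lem}
\begin{proof}
Fix $w\in A$. Let $t_1,t_2,t_3$ multiply $a_{n-2},a_{n-1},a_n$, respectively, by $w$ on the right. These automorphisms commute. The product of any non-empty subset of them is conjugate to $\tau_w$. For instance, $t_1t_2t_3$ fixes $a_{n-2}a_n^{-1}$ and $a_{n-1}a_n^{-1}$, which may replace $a_{n-2}$ and $a_{n-1}$ in the basis. Since $q$ is quadratic on $\langle t_1,t_2,t_3\rangle$,
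\[
q(\tau_w)=q(t_1t_2t_3)=\sum_{i<j}q(t_it_j)-\sum_iq(t_i)=0.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:unipotent}
Let $\Gamma\leqslant\Aut n$ have finite index, and let $\rho\colon\Gamma\to\GL_d(\C)$ be a representation. For every conjugate $T'$ of $T$, the group $\rho(\Gamma\cap T')$ is virtually unipotent.
\end{lem}
\begin{proof}
Passing to the induced representation, we may assume that $\Gamma=\Aut n$ and $T'=T$. Take any absolute value $|\cdot|$ on $\C$, archimedean or not. Put $q(g)=\sum(\log|\mu|)^2$, where $\mu$ runs over the eigenvalues of $\rho(g)$ with multiplicity. Commuting matrices can be triangularised simultaneously, so Lemma~\ref{lem:quadratic} applies to $q$.

Thus each eigenvalue of $\rho(\tau_w)$ has size $1$ for every absolute value on $\C$. It is therefore algebraic, and by Kronecker's theorem it is a root of unity. The finitely generated linear group $\rho(T)$ has a subgroup of finite index in which the eigenvalues of each element generate a torsion-free group \cite[Theorem 6.11]{Ra}. This subgroup is unipotent.
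\end{proof}

\section{The main results}

Put $C=C_1+2k$. The two preceding sections combine as follows.

\begin{prop}\label{prop:criterion}
Let $n\geqslant2k$, let $\Gamma\leqslant\Aut n$ have finite index, and let $\rho$ be an isometric action of $\Gamma$ on a Hadamard manifold. Let $0\leqslant r\leqslant2^{n-C\sqrt n}$. Suppose that
\begin{enumerate}
\item[(1)] $\rho(\Gamma\cap T')$ is finite for every conjugate $T'$ of $T$;
\item[(2)] in any family of pairwise commuting subgroups of $\rho(\Gamma)$ with property (T), at most $r$ members have no fixed point.
\end{enumerate}
Then $\Gamma$ has a global fixed point.
\end{prop}
\begin{proof}
Let $N$ be the kernel of the action of $\Aut n$ on the induced bundle. By (1), $T\cap N$ has finite index in $T$. Let $\Theta_S$ be the conjugates given by Proposition~\ref{prop:commuting}. Then $\eps(\Theta_S)=\eps(G_k)$ for every $S$.

Fix $\omega\in\Omega$. Its stabilisers in the groups $\Theta_S$ have property (T), being isomorphic to finite index subgroups of $\Aut k$. Their actions on $X_\omega$ commute pairwise. By (2), there are at most $r$ sets $S$ for which $\omega$ is not $\Theta_S$-elliptic. Averaging over $\omega$ gives
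\[
2^{n-2k+1}\eps(G_k)\leqslant r .
\]
Hence $\eps(G_k)<2^{-C_1\sqrt n}$, and Theorem~\ref{thm:C} provides a fixed point.
\end{proof}

In the remaining proofs we assume that $\Gamma\leqslant\Aut n$. The statements for $\Out n$ follow by taking preimages.

\begin{thm}\label{thm:A}
Let $n\geqslant 2k$, and let $\Gamma$ have finite index in $\Aut n$ or $\Out n$. Let $L\leqslant\GL_d(\R)$ be a real algebraic group of real rank at most $2^{n-C\sqrt n}$, and let $\rho\colon\Gamma\to L$ be a homomorphism. Then either $\rho(\Gamma)$ is relatively compact, or some transvection in $\Gamma$ is sent to a non-trivial unipotent element.
\end{thm}
\begin{proof}
If $\rho(\Gamma\cap T')$ is infinite for some conjugate $T'$ of $T$, then Lemma~\ref{lem:unipotent} gives the second alternative. Otherwise condition (1) of Proposition~\ref{prop:criterion} holds for the action on the Hadamard manifold $\GL_d(\R)/\mathrm O(d)$. A subgroup has a fixed point there exactly when it is relatively compact. So it remains to verify (2), with $r$ the real rank of $L$.

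Let $\Lambda_1,\dots,\Lambda_p\leqslant L$ be pairwise commuting groups with property (T), none of them relatively compact. Let $L_i$ be the Zariski closure of $\Lambda_i$, and let $\mathfrak s_i$ be a Levi subalgebra of its Lie algebra. Suppose that $\mathfrak s_i$ is zero or of compact type. Then $L_i$ is amenable. The Hausdorff closure of $\Lambda_i$ is then amenable and has property (T), so it is compact \cite[Chapter 1]{BHV}. This is excluded, so each $\mathfrak s_i$ has positive real rank. The $\mathfrak s_i$ are semisimple and commute pairwise, so their sum is direct. Hence $p\leqslant r$.
\end{proof}

The unipotent elements link $\rho$ with the construction of Grunewald and Lubotzky.

\begin{cor}\label{cor:homology}
In Theorem~\ref{thm:A}, suppose that $\Gamma\leqslant\Aut n$ and that $\rho(\Gamma)$ is not relatively compact. Then there are $g\in\Aut n$ and a characteristic finite index subgroup $K\leqslant g(A)$ with the following property. As a module over $\Delta=\Gamma\cap gG_kg^{-1}$, the Lie algebra of $L$ has a subquotient isomorphic to a non-zero quotient of $H_1(K,\R)$.
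\end{cor}
\begin{proof}
The proof above gives $g$ for which $\rho(\Gamma\cap gTg^{-1})$ is infinite. Identify $gTg^{-1}$ with $g(A)$. Choose a characteristic finite index subgroup $K$ which lies in $\Gamma$ and has unipotent image. The Zariski closure $U$ of $\rho(K)$ is a non-trivial unipotent group normalised by $\rho(\Delta)$. Let $\mathfrak u$ be its Lie algebra. The vector space $U/[U,U]\cong\mathfrak u/[\mathfrak u,\mathfrak u]$ is non-zero and is spanned by the image of $K$.
\end{proof}

There is also a consequence for integral representations and for the free representations of~\cite{Ki}.

\begin{cor}
Let $n\geqslant2k$ and $m\leqslant2^{n-C\sqrt n}$, and let $\Gamma$ have finite index in $\Aut n$ or $\Out n$. Let $\phi$ be a homomorphism from $\Gamma$ to $\GL_m(\Z)$ or to $\Out m$. If every transvection in $\Gamma$ acts on $\Z^m=H_1(F_m,\Z)$ with finite order, then $\phi$ has finite image.
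\end{cor}
\begin{proof}
The image in $\GL_m(\Z)$ is bounded by Theorem~\ref{thm:A}, and hence finite. The kernel of $\Out m\to\GL_m(\Z)$ is residually torsion-free nilpotent~\cite{BL}, so it has no non-trivial subgroup with property (T).
\end{proof}

\begin{thm}\label{thm:B}
Let $n\geqslant2k$, let $\Gamma$ have finite index in $\Aut n$ or $\Out n$, and let $r\leqslant2^{n-C\sqrt n}$ be a positive integer.
\begin{enumerate}
\item[(i)] Let $\Lambda$ be a cocompact lattice in a connected semisimple Lie group with finite centre whose simple factors have real rank at most $r$. Then every homomorphism $\Gamma\to\Lambda$ has finite image.
\item[(ii)] Let $M$ be a closed Riemannian manifold of non-positive curvature such that $\pi_1(M)$ does not contain $\Z^{r+1}$. Then every homomorphism $\Gamma\to\pi_1(M)$ is trivial.
\end{enumerate}
\end{thm}
\begin{proof}
(i) Elements of a cocompact lattice are semisimple in the adjoint representation. By Theorem~\ref{thm:A}, the image of $\Gamma$ in the automorphism group of each simple ideal of the Lie algebra is therefore relatively compact. The centre is finite, so the image in $\Lambda$ is relatively compact. It is also discrete, and hence finite.

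(ii) Let $\rho\colon\Gamma\to\pi_1(M)$ be a homomorphism. The group $\pi_1(M)$ acts properly on the universal cover of $M$, and all its non-trivial elements are hyperbolic. Form the induced bundle, and put $p=|\Omega|!$. For $g\in\Aut n$, let $q(g)$ be the sum over $\omega$ of the squared translation lengths of $g^p$ on $X_\omega$. The function $q$ is invariant under conjugation. By the Flat Torus Theorem \cite[II.7.1]{BH}, it is a quadratic form on each finitely generated abelian subgroup. By Lemma~\ref{lem:quadratic} it vanishes on every conjugate $T'$ of $T$. So $\rho(\Gamma\cap T')$ is trivial, which gives condition (1) of Proposition~\ref{prop:criterion}.

A subgroup of $\pi_1(M)$ with property (T) has trivial centre. Indeed, a non-trivial central element would generate an infinite cyclic direct factor of a finite index subgroup \cite[II.6.12]{BH}, which property (T) forbids. Hence $r+1$ pairwise commuting non-trivial subgroups with property (T) would generate their direct product, and this contains $\Z^{r+1}$. So (2) holds as well. Thus $\rho(\Gamma)$ fixes a point, and is trivial.
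\end{proof}

\subsection{Reformulating the statements}

In the manner of~\cite{Ki}, the result can be recorded as a bound on a function of $n$. Consider the unbounded homomorphisms from finite index subgroups of $\Out n$ to semisimple real algebraic groups under which every transvection has finite order. Let $\delta(n)$ be the least real rank of a target, with $\delta(n)=\infty$ if there is no such homomorphism. Theorem~\ref{thm:A} says that
\[
\delta(n)>2^{n-C\sqrt n}\qquad\text{for }n\geqslant2k .
\]
The analogy with $\GL_n(\Z)$ suggests that $\delta(n)=\infty$ for large $n$. The rank of the target enters our proof only through condition (2) of Proposition~\ref{prop:criterion}. By Theorem~\ref{thm:C}, it would be enough to show that, under every such homomorphism $\rho$, the groups $\rho(\Gamma\cap g^{-1}G_kg)$ are unbounded for a proportion less than $2^{-C_1\sqrt n}$ of the cosets $g\Gamma$.

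\end{document}
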